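\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Note}[Thm]{Note}

\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Removal of Singularities]{Removal of Singularities in Codimension Two\\ and the Carath\'eodory Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{{\bf Introduction}}

Behind the Carath\'eodory conjecture lies a general question: when must a smooth map have singular points that topology does not require? We prove the following, in every dimension and for singularities of every order:

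\medskip
\noindent{\bf Main Theorem.} {\it A tame singularity is removable, inside any open differential relation, if its fibres have codimension at least two and contain no open piece of a critical flat. For singularities with constant coefficients both conditions are necessary.}
\medskip

A singularity of order $r$ is a closed condition $\Sigma$ on the $r$-jet of a map $f$. Its fibres are obtained by fixing the derivatives of order less than $r$, and it is tame if it is subanalytic in suitable coordinates. Suppose that $f$ satisfies an open condition $\cR$, such as convexity, and that its $r$-th derivatives, treated as independent variables, can be moved off $\Sigma$ within $\cR$. Removability means that $f$ itself can then be moved off $\Sigma$ within $\cR$, by a $C^{r-1}$-small homotopy, with parameters and relative to closed sets.

A critical flat is a condition of the form $d(Lf)=\mathrm{constant}$, where $L$ is a non-zero scalar operator of order $r-1$. Such a condition is rigid because a function on a closed manifold has a maximum. The Main Theorem says that in codimension two and higher there is no other source of rigidity. Precise definitions are in section \ref{s:jets}, and the exact form of the converse is Proposition \ref{p:converse}.

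The classical singularity of codimension two is the umbilic point, and Carath\'eodory conjectured that a closed convex surface has at least two of them, where topology requires one. Guilfoyle and Klingenberg \cite{GK} translated this into a statement about complex points of Lagrangian surfaces, and proposed a proof by holomorphic discs. The statement is, however, false for smooth surfaces. A counterexample was announced in 2026 by Alp\"oge, who credits J.-P. Smith, and a simpler one is given with full proofs by Ando and Umehara \cite{AU}. No result of \cite{GK} is used here.

The Main Theorem shows that the coincidence of principal curvatures is removable in every dimension, even within the class of convex hypersurfaces (Theorem \ref{t:hyp}). In particular it settles the Carath\'eodory problem in all dimensions:

\begin{Thm}\label{t:cara}
The least number of points with a repeated principal curvature on a closed, smooth, strictly convex hypersurface in ${\mathbb E}^{n+1}$ is zero if $n=1,3,7$, and one for every other $n$. It is attained arbitrarily $C^\infty$-close to the round sphere, and for $n=1,3,7$ by real analytic hypersurfaces.
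\end{Thm}

The case $n=2$ is the counterexample just mentioned. We also obtain an $h$-principle for the inequality $Df\neq0$, where $D$ is a linear differential operator (Theorem \ref{t:linear}), and a convex surface with exactly one affine umbilic (Theorem \ref{t:affine}).

Gromov's convex integration \cite{Gr} does not reach these singularities. For a scalar function it moves the jet along lines, and a line is disconnected by a single singular point. Our proof replaces it by two constructions.

The first transports the jet of $f$ along any prescribed path, on the complement of finitely many small islands. On the islands the jet stops somewhere on the way, so the condition $\cR$ is never violated. Since each island is small it sees essentially one path, and one path can be moved off a set of codimension two.

What remains is to cover a short distance close to $\Sigma$. This is done by periodic functions of two variables which, following \cite{AU}, we call seeds. A second order perturbation argument produces a seed wherever $\Sigma$ is not tangent to a critical flat. Where it is tangent, a seed is produced from its curvature. If both constructions fail on an open set, then $\Sigma$ contains a piece of a critical flat.

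Section 2 sets up the problem and deduces the Main Theorem from the results of the three sections after it. Section 3 contains the transport of jets, section 4 the removal of a single stratum, and section 5 the construction of the seeds. The geometric consequences are drawn in section 6, and section 7 compares our methods with earlier work.

\medskip
\noindent{\bf Note}: The words {\em fibre} and {\em vertical} always refer to the projection from $r$-jets to $(r-1)$-jets. The codimension of a fibre of $\Sigma$ is measured in the space of $r$-th derivatives.

\section{{\bf Strategy and Proof}}

\subsection{Formulation in the jet bundle}\label{s:jets}

Let $M$ be a compact $n$-manifold, possibly with boundary, $E\to M$ a vector bundle of rank $q$, and $r\geq1$. Give the jet bundle $J^r=J^r(E)$ a Euclidean norm, and let $V$ be the kernel of $\pi:J^r\to J^{r-1}$.

In local frames, $V$ is the space of homogeneous polynomial maps $\R^n\to\R^q$ of degree $r$. We write $D^ru\in V$ for the term of degree $r$ in the Taylor expansion of $u$, and $\xi^r\otimes a$ for the polynomial $y\mapsto(\xi\cdot y)^ra/r!$. An element $P$ of $V^*$ is a scalar operator $P(\partial)$ of order $r$. We identify it with its symbol $P(\xi)$, a row of $q$ homogeneous polynomials, so that $P(\xi^r\otimes a)=P(\xi)a$.

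\begin{Def}
For a non-zero row $L(\xi)$ of homogeneous polynomials of degree $r-1$, put
\[
Z_L=\{\,v\in V\;|\;L(\partial)v=0\,\}.
\]
A {\it critical flat} is an affine subspace of a fibre of $\pi$ which is a translate of some $Z_L$.
\end{Def}

Thus $D^ru\in Z_L$ exactly at the critical points of the function $L(\partial)u$. The annihilator of $Z_L$ consists of the products $\ell L$, where $\ell(\xi)$ is a linear form.

\begin{Def}
Let $\cR\subset J^r$ be open. A {\it singularity} is a relatively closed set $\Sigma\subset\cR$. It is {\it tame} if, near each of its points, it is subanalytic in some coordinates $(b,v)$ of the following kind: $b$ is a smooth chart of $J^{r-1}$, and $v\in V$ is defined by an origin in the fibre and frames of $TM$ and $E$, all depending smoothly on $b$.
\end{Def}

To include parameters, let $\Lambda$ be a cube, possibly a point, put $X=M\times\Lambda$, and let $A\subset X$ be closed. All bundles are pulled back to $X$, and jets are taken along $M$.

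\begin{Def}\label{d:passage}
Let $\Omega\subset\cR$ be open. A {\it formal passage from $\cR$ to $\Omega$} is a pair $(f,\gamma)$, where $f$ is a continuous family of smooth sections of $E$ and $\gamma_t$, $0\leq t\leq1$, is a continuous path of sections of $V$ over $X$, vanishing near $A$, such that
\[
\gamma_0=0,\qquad\qquad F_t:=j^rf+\gamma_t\in\cR,\qquad\qquad F_1\in\Omega .
\]
A {\it deformation} is a continuous path of formal passages along which nothing changes near $A$. It is {\it $\eps$-small} if $j^{r-1}f$ stays within $\eps$ of its initial value.

The singularity $\Sigma$ is {\it removable} in $\cR$ if, for all $\Lambda$, $A$ and $\eps>0$, every formal passage from $\cR$ to $\cR\setminus\Sigma$ has an $\eps$-small deformation to one with $\gamma=0$.
\end{Def}

\begin{Note}
During such a deformation $j^rf$ remains in $\cR$, and at the end it misses $\Sigma$. Taking $A=M\times\partial\Lambda$, we see that the solutions of $\cR\setminus\Sigma$ include into the formal passages by a weak homotopy equivalence. For $\cR=J^r$ this is the $C^{r-1}$-dense, parametric and relative $h$-principle for the complement of $\Sigma$.
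\end{Note}

\begin{Ex}\label{ex:curves}
Let $n=r=2$ and $q=1$, so that $V$ has coordinates $(f_{xx},f_{xy},f_{yy})$. The critical flats are the lines parallel to a matrix of rank one. Consider three curves in $V$.
\begin{enumerate}
\item The umbilic line $(t,0,t)$ is removable.
\item The line $(0,0,t)$ is the critical flat $d(f_x)=0$, and is not removable.
\item The cubic $(t^3/3,t^2/2,t)$ is tangent to a critical flat at every point, but contains no segment. It is removable.
\end{enumerate}
\end{Ex}

\subsection{Patterns and exits}

A {\it pattern} is a smooth map $u:\R^n\to\R^q$ which is periodic with respect to some lattice. A {\it pattern family} is a smooth family of patterns $u_\lambda$, $0\leq\lambda\leq1$, with a common lattice and with $u_0=0$. We put $U_\lambda=D^ru_\lambda$. Any statement about $U_\lambda$ is required to hold at every point of $\R^n$.

The only property of a stratum that the removal will use, apart from its codimension, is the following.

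\begin{Def}\label{d:exit}
Let $S\subset J^r$ be a $C^3$ submanifold on which $\pi$ has locally constant rank, and whose fibres have codimension at least two. A vector $e_0\in V$ is an {\it exit} at $z_0\in S$ if $(z_0,e_0)$ has a neighbourhood $\mathcal N$ in $S\times V$ with the following property. For every $\kappa>0$ there is a $\delta>0$ such that each $(z,e)\in\mathcal N$ admits a pattern family with $|U_\lambda|<\kappa$ and
\begin{enumerate}
\item[(a)] $z+\tau e+U_\lambda\notin S$ for $0<\tau\leq\delta$ and all $\lambda$,
\item[(b)] $z+\tau e+U_1\notin S$ for $|\tau|\leq\delta$.
\end{enumerate}
We call $S$ {\it soft} if the exits at each of its points form a non-empty connected set.
\end{Def}

Being an exit is an open condition on $(z_0,e_0)$. The pattern $u_1$ is the seed: by (a) it can be switched on at a point just off $S$, and by (b) this point can then be moved through $S$.

\subsection{Proof of the Main Theorem}

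Let $\Sigma\subset\cR$ satisfy the hypotheses and let $\Omega\subset\cR\setminus\Sigma$ be open. We claim that every formal passage from $\cR$ to $\Omega$ has arbitrarily small deformations to a formal passage from $\cR\setminus\Sigma$ to $\Omega$.

The proof is by induction on the dimension of $\Sigma$, starting with the empty set. By Theorem \ref{t:strat} there is a tame singularity $\Sigma'\subset\Sigma$ of smaller dimension such that $S=\Sigma\setminus\Sigma'$ is soft. The conditions on the fibres are inherited by $\Sigma'$, so we may first deform to a formal passage from $\cR\setminus\Sigma'$ to $\Omega$. Since $S$ is closed in $\cR\setminus\Sigma'$, Theorem \ref{t:remove} gives a further deformation to a formal passage from $\cR\setminus\Sigma$ to $\Omega$. This proves the claim.

Now take $\Omega=\cR\setminus\Sigma$. After the deformation the whole path $F_t$ lies in $\Omega$, and we finish by replacing $\gamma_t$ with $\gamma_{\mu t}$ and decreasing $\mu$ to zero. Hence $\Sigma$ is removable.

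The second assertion of the Main Theorem is the following.

\begin{Prop}\label{p:converse}
Let $\Sigma_0\subset V$ be closed, subanalytic and nowhere dense. For $c\in V$ and an open set $O\subset V$, consider maps $f:T^n\to\R^q$ and put
\[
\cR=\{c+D^rf\in O\},\qquad\qquad \Sigma=\{c+D^rf\in\Sigma_0\cap O\}.
\]
Then $\Sigma$ is removable in $\cR$ for all $c$ and $O$ iff $\Sigma_0$ has codimension at least two and contains no open piece of a critical flat.
\end{Prop}

\begin{proof}
Sufficiency has just been proved. Suppose that $\Sigma_0$ contains $(c+Z_L)\cap O$, where $O$ is a ball about $c$. The map $f=0$, with a segment from $c$ to a point of $O\setminus\Sigma_0$, is a formal passage. But every solution $f$ of $\cR$ meets $\Sigma$ at a maximum of $L(\partial)f$.

Suppose instead that $\Sigma_0$ has codimension one. Near some point $p$ it is a smooth hypersurface. Let $\ell$ be the signed distance from its tangent plane at $p$, and $O$ a ball about $p$ of radius $\rho$ so small that $\ell>-\rho/2$ on the upper side $O^+$ of $\Sigma_0$. Choose $c\in O$ with $\ell(c)<-\rho/2$, and take $f=0$ with a segment from $c$ into $O^+$. The end of this formal passage stays in $O^+$ under any deformation. However, $c+D^rf$ has mean value $c$, so it cannot take all its values in $O^+$.
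\end{proof}

\section{{\bf Transport of Jets Along a Path}}\label{s:transport}

Fix a metric on $X$. By {\it $\eps$-islands} we mean finitely many pairwise disjoint compact subsets of $X$, each of diameter less than $\eps$.

A section of $V$ is {\it principal} if it has the form $(d\theta)^r\otimes a$, where $\theta$ is a linear function in a product chart of $X$, the differential is taken along $M$, and $a$ is a smooth section of $E$ with compact support in the chart.

\begin{Lem}\label{l:segment}
Let $p=(d\theta)^r\otimes a$ be principal and $\eps>0$. There are a smooth section $u$ of $E$ over $X$, supported in the support of $a$, and a smooth function $s:X\to[0,1]$, equal to $1$ outside some $\eps$-islands, such that $|j^ru-sp|<\eps$.
\end{Lem}

\begin{proof}
Let $d=\dim X$, and choose linear coordinates $\theta_1,\dots,\theta_d$ on the chart, all very close to $\theta$. Let $\beta:\R\to[0,1]$ be smooth, of period $1$, equal to $1$ near the integers, and with very small mean $\bar\beta$. Let $h$ be periodic with $h^{(r)}=\beta-\bar\beta$. Put
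\[
c_0=1,\qquad c_i=c_{i-1}\big(1-\beta(N_i\theta_i)\big),\qquad
u=\sum_{i=1}^dN_i^{-r}h(N_i\theta_i)\,c_{i-1}a .
\]
The function $c_{i-1}$ depends only on $N_1,\dots,N_{i-1}$. If the $N_i$ are chosen large, in this order, then $j^ru$ is as close as we please to
\[
\sum_{i=1}^d\big(\beta(N_i\theta_i)-\bar\beta\big)\,c_{i-1}\,(d\theta_i)^r\otimes a .
\]
Now $\sum\beta(N_i\theta_i)c_{i-1}=1-c_d$. As $\bar\beta$ is small and $\theta_i$ is close to $\theta$, we obtain $|j^ru-(1-c_d)p|<\eps$.

Let $s=1-\rho c_d$, where $\rho$ is a cut-off in the chart which equals $1$ on the support of $a$. The function $c_d$ vanishes near every hyperplane $N_i\theta_i\in\mathbb Z$. Hence $s=1$ outside finitely many disjoint closed parallelepipeds, whose diameters are small when the $N_i$ are large.
\end{proof}

\begin{Thm}\label{t:islands}
Let $\gamma_t$, $0\leq t\leq1$, be a continuous path of sections of $V$ over $X$ which vanishes near $A$ and has $\gamma_0=0$. For every $\eps>0$ there are a smooth section $u$ of $E$ over $X$, vanishing near $A$, and a continuous function $s:X\to[0,1]$, equal to $1$ outside some $\eps$-islands, such that
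\[
|j^ru(x)-\gamma_{s(x)}(x)|<\eps\qquad\mbox{for all }x\in X .
\]
\end{Thm}

\begin{proof}
The vectors $\xi^r\otimes a$ span $V$. Using a fixed partition of unity, any smooth section of $V$ is therefore a sum of a fixed number of principal sections, each supported in its support and bounded by a fixed multiple of its norm. Approximate $\gamma$ by a smooth path, and decompose in this way its increments over a fine subdivision of $[0,1]$. This reduces the proof to a polygonal path, which we parameterize by $[0,l]$:
\[
\gamma_{i-1+t}=\gamma_{i-1}+tp_i\qquad(0\leq t\leq1),
\]
where $p_1,\dots,p_l$ are principal and vanish near $A$.

We use induction on $l$, the case $l=1$ being Lemma \ref{l:segment}. Suppose that $u$ and $s:X\to[0,l-1]$ have been found for the first $l-1$ segments, with $s=l-1$ outside $\eps$-islands $K_i$. Enlarge the $K_i$ to compact neighbourhoods $\hat K_i$ which are still $\eps$-islands. Choose a smooth $\chi:X\to[0,1]$ which is $0$ on the $K_i$ and $1$ outside the $\hat K_i$.

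Apply Lemma \ref{l:segment} to $\chi p_l$ with a much smaller $\eps'$, to get $u'$, $s'$ and $\eps'$-islands $K_j'$. Since $s=l-1$ wherever $\chi\neq0$,
\[
\gamma_s+s'\chi p_l=\gamma_{s+s'\chi}.
\]
Thus $u+u'$ and $s+s'\chi$ satisfy the required estimate, and $s+s'\chi=l$ outside the sets $\hat K_i$ and $K'_j$.

For small $\eps'$, each $K'_j$ meets at most one $\hat K_i$. Adjoin to each $\hat K_i$ those $K_j'$ which meet it, and keep the other $K'_j$ as they are. The resulting compact sets are disjoint, because the $K_j'$ are, and their diameters are less than $\eps$.
\end{proof}

Since $\gamma$ is vertical, the estimate implies that $u$ is $C^{r-1}$-small along $M$.

\section{{\bf Removal of a Soft Submanifold}}\label{s:removal}

Throughout this section $\cR\subset J^r$ is open, and $S\subset\cR$ is a soft submanifold which is closed in $\cR$.

\subsection{Bridges}

\begin{Def}
Let $z\in\cR$, $w\in V$ and $\kappa>0$. The pair $(z,w)$ is {\it $\kappa$-bridged} if $|w|<\kappa$ and there is a pattern family with $|U_\lambda|<\kappa$ such that
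\begin{equation}\label{e:bridge}
z+w+U_\lambda\in\cR\setminus S,\qquad z+\tau w+U_1\in\cR\setminus S\qquad\mbox{for all }\lambda,\tau\in[0,1].
\end{equation}
\end{Def}

In particular $z+w\notin S$. The points in (\ref{e:bridge}) form a compact set, so in a local chart the same pattern family bridges all pairs near $(z,w)$.

\begin{Lem}\label{l:bridge}
Let $z_t$, $0\leq t\leq1$, be a smooth vertical path in $\cR$ with $z_1\notin S$, and let $\kappa>0$. There is a continuous path $w_t$ in $V$, with $w_1=0$, such that every pair $(z_t,w_t)$ is $\kappa$-bridged.
\end{Lem}

\begin{proof}
We may assume that the $2\kappa$-neighbourhood of the path lies in $\cR$. Let $T$ be the compact set of $t$ with $z_t\in S$. Consider the pairs $(t,e)$ such that either $t\notin T$ or $e$ is an exit at $z_t$. They form an open subset of $[0,1]\times V$ whose slices are non-empty and connected. Joining locally constant choices by paths in the slices, we find a smooth $e_t$ whose graph lies in this set and which has $e_1=0$.

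Cover $\{(z_t,e_t)\,|\,t\in T\}$ by finitely many neighbourhoods $\mathcal N_i$ as in Definition \ref{d:exit}. Put
\[
w_t=\delta\hat e_t,\qquad\qquad \hat e_t=e_t+(1-t)v,
\]
where $\delta>0$ and $v\in V$ are small. Then $|w_t|<\kappa$, and conditions (a) and (b) are available with this $\delta$ on each $\mathcal N_i$. Moreover, since $S$ is closed, if $z\in S$ lies on the segment from $z_t$ to $z_t+w_t$, then $(z,\hat e_t)$ lies in some $\mathcal N_i$.

The vectors $v$ for which the path $z_t+w_t$ meets $S$ form the image of a $C^1$ map, defined on the product of $[0,1)$ with a fibre of $S$. This product has dimension less than $\dim V$, so we can choose $v$ outside the image.

If the segment from $z_t$ to $z_t+w_t$ misses $S$, the zero family is a bridge. Otherwise it contains a point $z\in S$, and $z_t+w_t=z+\tau\hat e_t$ with $0<\tau\leq\delta$. Then (a) and (b) for the pair $(z,\hat e_t)$ give (\ref{e:bridge}).
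\end{proof}

\subsection{The removal}

\begin{Thm}\label{t:remove}
Let $\Omega\subset\cR\setminus S$ be open. Every formal passage from $\cR$ to $\Omega$ has arbitrarily small deformations to a formal passage from $\cR\setminus S$ to $\Omega$.
\end{Thm}

\begin{proof}
Let $(f,\gamma)$ be the passage and $F_t=j^rf+\gamma_t$. We may assume that $\gamma$ is smooth, and we reparameterize paths without comment. Fix $\kappa>0$ such that, in each space $J^r_x$, the closed $5\kappa$-ball about $F_t(x)$ lies in $\cR$, and that about $F_1(x)$ lies in $\Omega$.

\medskip
\noindent{\it Step 1: moving all but a short initial segment off $S$.}
For each $x_0\in X$ apply Lemma \ref{l:bridge} to the path $F_t(x_0)$, and regard $w_t$ as constant in a chart. There are a neighbourhood of $x_0$ and an $\eta>0$ such that $(F_t(x)+\zeta,w_t)$ is $\kappa$-bridged for all $t$, all $x$ in the neighbourhood and all $\zeta\in J^r_x$ with $|\zeta|<\eta$. Take a finite subcover, and let $\eps$ be smaller than $\kappa$, than each of the numbers $\eta$, and than a Lebesgue number of the cover.

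Let $\rho:[0,1]\to[0,1]$ vanish near $0$ and have $\rho(1)=1$. Apply Theorem \ref{t:islands} on $X\times[0,1]$ to the path $\gamma_{\rho(\mu)t}$, where $\mu$ is the new parameter. We get $u^\mu$ and $s^\mu$, with $u^\mu=0$ near $A$ and near $\mu=0$. The sections $f+u^\mu$, with the paths
\[
\gamma_t-\gamma_{\rho(\mu)s^\mu},\qquad\rho(\mu)s^\mu\leq t\leq1,
\]
form a deformation of $(f,\gamma)$. Write $f'=f+u^1$ and $s=s^1$. The final path in $J^r$ is $F_t+\zeta$, $s\leq t\leq 1$, where $\zeta=j^ru^1-\gamma_s$ has norm less than $\eps$.

Each island of $s$ lies in a member of the cover. On it we use the corresponding $w_t$, and off the islands we put $w_t=0$. We also put $w_t=0$ on any island on which $\gamma$ vanishes identically. For small $\eps$ this includes all islands near $A$.

Deform the path linearly into the one which runs straight from $j^rf'=F_s+\zeta$ to $j^rf'+w_s$ and then follows the {\it tail}
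\[
F_t+\zeta+w_t,\qquad s\leq t\leq1 .
\]
This is continuous in $x$, because $w_1=0$ and $s=1$ on the boundary of each island. Write $w=w_s$, a continuous section of $V$ which vanishes near $A$. By construction $(j^rf'(x),w(x))$ is $\kappa$-bridged for every $x$, while the tail lies in $\cR\setminus S$ and ends in $\Omega$.

\medskip
\noindent{\it Step 2: inserting the seeds.}
By compactness there are a finite cover of $X$ by charts, a pattern family for each chart, and an $\eta'\in(0,\kappa)$, such that the family bridges $(j^rf'(x)+\zeta',w(x))$ for all $x$ in the chart and all $|\zeta'|<\eta'$. Decrease $\eta'$ so that the tail, translated by any such $\zeta'$, still lies in $\cR\setminus S$ and ends in $\Omega$.

Apply Theorem \ref{t:islands} to the path $tw$, with $\eps'$ smaller than $\eta'/2$ and than a Lebesgue number of this cover. We get $u'$, $s'$ and islands $K_i$. Choose cut-offs $\chi_i$, equal to $1$ on $K_i$, whose supports are disjoint and have diameter less than $\eps'$. Let $u^i_\lambda$ be the family of a chart containing the support of $\chi_i$. If $w$ vanishes on this support, take the zero family instead. For large $N$ define
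\[
f''=f'+u'+\sum_iN^{-r}u^i_{\chi_i(x)}(Nx),
\]
where $Nx$ is formed from the coordinates of $M$ in the chart. On the support of $\chi_i$ we have
\[
j^rf''=j^rf'+\zeta'+s'w+U^i_{\chi_i(x)}(Nx),\qquad|\zeta'|<\eps'+O(1/N)<\eta' .
\]
Elsewhere the same formula holds without the last term.

Starting from $j^rf''$, first increase the coefficient of $w$ from $s'$ to $1$. Then decrease the index of $U^i$ from $\chi_i(x)$ to $0$. Finally follow the tail, translated by $\zeta'$. The first stage is stationary unless $x\in K_i$, in which case $\chi_i(x)=1$. By (\ref{e:bridge}) the whole path therefore lies in $\cR\setminus S$, and we have a formal passage from $\cR\setminus S$ to $\Omega$.

Before they reach their tails, this path and the path of Step 1 both lie in the ball of radius $3\kappa$ about $j^rf'$, which is contained in $\cR$. Their tails differ by $\zeta'$. Hence linear interpolation between the two passages is a deformation. Nothing has changed near $A$, and the change in $j^{r-1}f$ is $O(\eps+\eps'+1/N)$ throughout.
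\end{proof}

\section{{\bf Existence of Seeds}}\label{s:seeds}

Let $S\subset J^r$ be a $C^3$ submanifold on which $\pi$ has constant rank, with fibres of codimension $m\geq2$. In this section $d$ and $\Hess$ denote the vertical differential and Hessian of a function on $J^r$.

Near a point $z_0\in S$ choose $C^3$ functions $\Phi_1,\dots,\Phi_m$ which vanish on $S$ and have independent differentials $d\Phi_i\in V^*$. These span the conormal space of the fibre of $S$. Their symbols are the rows of an $m\times q$ matrix $\sigma(\xi)$.

\begin{Def}
A point of $S$, or the symbol $\sigma$ at that point, is of {\it gradient type} if $d\Phi_i=k_iL$ for some linear forms $k_i(\xi)$ and some row $L(\xi)$ of degree $r-1$.
\end{Def}

Equivalently, the tangent space of the fibre contains some $Z_L$. This is a closed condition.

\subsection{A criterion for exits}

\begin{Lem}\label{l:criterion}
Let $\varphi,\psi$ be linear combinations of the $\Phi_i$, with $d\varphi(e_0)=0<d\psi(e_0)$ at $z_0$. Suppose there are constants $c,C>0$ such that every $z\in S$ near $z_0$ admits a pattern family with
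\begin{equation}\label{e:gain}
|U_\lambda|\leq C\lambda,\qquad\quad(\psi+C|\varphi|)(z+U_\lambda)\geq c\lambda^2\qquad\quad\mbox{for }0\leq\lambda\leq c.
\end{equation}
Then $e_0$ is an exit at $z_0$.

The hypothesis (\ref{e:gain}) holds if the operators $Q=d\varphi$ and $P=d\psi$ at $z_0$ admit a pattern $u$ such that
\begin{equation}\label{e:seed}
Pu>0\quad\mbox{wherever}\quad Qu=0 .
\end{equation}
\end{Lem}

\begin{proof}
The function $\Psi=\psi+C|\varphi|$ is Lipschitz and vanishes on $S$. Near $z_0$ it is strictly increasing in every direction $e$ close to $e_0$. Given $\kappa$, stop the family at a small $\lambda_1$ with $C\lambda_1<\kappa$. Then $\Psi(z+\tau e+U_\lambda)>0$ for small $\tau>0$ and $\lambda\leq\lambda_1$, which is (a). Also $\Psi(z+\tau e+U_{\lambda_1})\geq c\lambda_1^2-O(|\tau|)$, which gives (b) with a uniform $\delta$.

If (\ref{e:seed}) holds then, by periodicity, $Pu+C|Qu|$ has a positive lower bound for large $C$. The family $\lambda u$ then satisfies (\ref{e:gain}), even with $c\lambda$ on the right.
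\end{proof}

\subsection{Symbols which are not of gradient type}

\begin{Lem}\label{l:scalar}
Let $P$ and $Q$ be non-zero homogeneous polynomials of degree $r$, such that $Q/P$ in lowest terms has numerator and denominator of degree at least two. Suppose that $P(\xi)=0$ and $Q(\xi)\neq0$ for some real $\xi$. Then there is a scalar pattern satisfying (\ref{e:seed}).
\end{Lem}

\begin{proof}
Scale $Q$ so that $Q(\xi)=1$, and write $Q/P=Q_0/P_0$ in lowest terms. For generic $\eta$ we have $P(\eta)\neq0$ and, by Gauss's lemma, the polynomials $Q_0(\tau\xi+\eta)$ and $P_0(\tau\xi+\eta)$ in $\tau$ are coprime. The first has degree at least two, since $Q_0(\xi)\neq0$. Their quotient is therefore not an affine function of $\tau$. Hence
\begin{equation}\label{e:indep}
P(\tau\xi+\eta),\qquad\tau P(\tau\xi+\eta),\qquad Q(\tau\xi+\eta)
\end{equation}
are linearly independent. By homogeneity they remain so over $\mathbb C$ when $\eta$ is replaced by $i\eta$.

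We use $2\pi$-periodic functions of $y_1=\xi\cdot y$ and $y_2=\eta\cdot y$. Choose $v_0(y_1)$ with $v_0^{(r)}=\sin y_1$, so that $Qv_0=\sin y_1$ and $Pv_0=0$.

Let $v_1={\rm Re}\,(h(y_1)e^{iy_2})$. By the independence of (\ref{e:indep}) we can prescribe the $r$-jets of the periodic function $h$ at $\alpha=0$ and $\alpha=\pi$ so that, on the lines $y_1=\alpha$,
\[
Pv_1=0,\qquad\quad\partial_1Pv_1=-\cos\alpha\,\cos y_2,\qquad\quad Qv_1=\cos y_2 .
\]
Since $P(\eta)\neq0$, we can choose $v_2(y_2)$ with $Pv_2=-\frac12\cos2y_2$.

Put $u=v_0+\eps v_1+\eps^2v_2$. For small $\eps$ the zeros of $Qu$ on the torus are the two curves
\[
y_1=\alpha-\eps\cos\alpha\,\cos y_2+O(\eps^2).
\]
On these curves
\[
Pu=\eps^2\cos^2y_2-{\textstyle\frac12}\eps^2\cos2y_2+O(\eps^3)={\textstyle\frac12}\eps^2+O(\eps^3)>0 .
\]
\end{proof}

\begin{Prop}\label{p:nongrad}
If $z_0$ is not of gradient type, the exits at $z_0$ form a non-empty connected set.
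\end{Prop}

\begin{proof}
We show that, after a linear change of the $\Phi_i$, every $e$ with $(d\Phi_1(e),d\Phi_2(e))\neq0$ is an exit. These vectors form a dense connected subset of $V$, which suffices.

Suppose first that $\sigma(\xi)$ has rank at least two for some $\xi$, say with its first two rows independent. Choose a basis $\varphi,\psi$ of the span of $\Phi_1,\Phi_2$ with $d\varphi(e)=0<d\psi(e)$. There is a periodic vector function $u$ of $y_1=\xi\cdot y$ with $Qu=\sin y_1$ and $Pu=\cos2y_1$. It satisfies (\ref{e:seed}).

Otherwise all $2\times2$ minors of $\sigma$ vanish identically. Then $\sigma=aB$, where $a$ is a column of homogeneous polynomials without common factor and $B$ is a row. The entries of $a$ are linearly independent, so they are not constants, and they are not linear since $z_0$ is not of gradient type. Thus their degree is at least two. Divisibility by an irreducible factor of $a_1$ is a proper linear condition on their span, so we may assume that $a_1$ and $a_2$ are coprime.

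Use only patterns with a single non-zero component, corresponding to a non-zero entry of $B$. In the span of $\Phi_1,\Phi_2$ choose $\varphi\neq0$ with $d\varphi(e)=0$, and a covector $\xi$ at which its scalar symbol $Q$ is not zero. Then choose $\psi\neq0$ in the span whose scalar symbol $P$ vanishes at $\xi$. It is independent of $\varphi$, so $d\psi(e)\neq0$, and we fix its sign so that $d\psi(e)>0$. Lemmas \ref{l:scalar} and \ref{l:criterion} now apply.
\end{proof}

\subsection{Symbols of gradient type}

Suppose now that every point of $S$ near $z_0$ is of gradient type, so that $d\Phi_i=k_iL$ with independent $k_i$. The pair $(k_1,k_2)$ spans the kernel of the linear map $(\ell_1,\ell_2)\mapsto\ell_2\,d\Phi_1-\ell_1\,d\Phi_2$ on pairs of linear forms. Hence the $k_i$ and $L$ can be taken to be $C^2$ functions on $S$.

Each $w\in Z_L$ is tangent to the fibre of $S$. We denote the derivative of $L$ in this direction by $L'(w)$.

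\begin{Def}
Such a point is {\it curved} if $L'(w)$ is not a real multiple of $L$ for some $w\in Z_L$.
\end{Def}

This is an open condition, independent of the scaling of $L$. Every point of the cubic in Example \ref{ex:curves} is curved.

\begin{Lem}\label{l:flat}
If no point near $z_0$ is curved, then $S$ contains an open piece of a critical flat.
\end{Lem}

\begin{proof}
For $w\in Z_{L(z_0)}$, consider the vector field on the fibre of $S$ whose value at $z$ is the orthogonal projection of $w$ to $Z_{L(z)}$. Along its integral curve from $z_0$, the row $L$ changes only by a scalar factor, so $Z_L$ is constant. The curve is therefore $z_0+tw$. Its time of existence is uniform for $|w|\leq1$, so $S$ contains a neighbourhood of $z_0$ in $z_0+Z_{L(z_0)}$.
\end{proof}

To make use of the curvature we must detect it on functions of two variables. For a 2-plane $\Pi$ of covectors, let $Z_\Pi$ consist of the elements of $Z_L$ which are polynomials in the functions $\xi\cdot y$, $\xi\in\Pi$. Let $\psi$ lie in the span of $\Phi_1,\Phi_2$, with $d\psi=kL$. We say that $\Pi$ is {\it admissible} for $\psi$ if $k_1,k_2$ are independent on $\Pi$ and $k|_\Pi$ does not divide $L|_\Pi$.

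\begin{Lem}\label{l:planar}
At a curved point there are $\psi$ in the span of $\Phi_1,\Phi_2$, a plane $\Pi$ admissible for $\psi$, and $w\in Z_\Pi$, such that $\Hess\psi(w,w)\neq0$.
\end{Lem}

\begin{proof}
As $L$ has only finitely many linear factors, we can choose $\psi\neq0$ so that $k$ does not divide $L$. Admissible planes are then generic. For any row $B$ of degree $r-1$ and linear form $\ell$, unique factorization gives
\begin{equation}\label{e:divide}
kB=\ell L\quad\Longrightarrow\quad B\in\R L ,
\end{equation}
and the same holds after restriction to an admissible plane.

Differentiate $d\psi=kL$ along $w\in Z_L$ and evaluate on $\tilde w\in Z_L$. The term containing the derivative of $k$ vanishes, and we find
\[
\Hess\psi(w,\tilde w)=\langle kL'(w),\tilde w\rangle=\langle L'(w),k(\partial)\tilde w\rangle .
\]
By (\ref{e:divide}), and because the point is curved, this form is not zero on $Z_L$. It depends on $\tilde w$ only through $k(\partial)\tilde w$, and it is symmetric. Hence
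\[
\Hess\psi(w,\tilde w)=H\big(k(\partial)w,k(\partial)\tilde w\big)
\]
for a non-zero symmetric form $H$ on $k(\partial)Z_L$.

The space $k(\partial)Z_L$ lies in the hyperplane $Y$ of homogeneous polynomial maps of degree $r-1$ which are killed by $L(\partial)$. Define $Y_\Pi\subset Y$ in the same way as $Z_\Pi$. For admissible $\Pi$ the map $k(\partial):Z_\Pi\to Y_\Pi$ is onto, since (\ref{e:divide}) says that its transpose is injective.

Choose a basis $p_i=\xi_i^{r-1}\otimes a_i$ of the homogeneous polynomial maps of degree $r-1$. For a generic choice, each pair $\xi_i,\xi_j$ spans an admissible plane $\Pi_{ij}$, and we can scale so that $L(\partial)p_i=1$. The differences $p_i-p_j$ lie in $Y_{\Pi_{ij}}$ and span $Y$. By polarization, $H(p_i-p_j,p_i-p_j)\neq0$ for some $i,j$. Take $\Pi=\Pi_{ij}$ and $w\in Z_\Pi$ with $k(\partial)w=p_i-p_j$.
\end{proof}

\begin{Prop}\label{p:curved}
If $z_0$ is curved, the exits at $z_0$ form a non-empty connected set.
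\end{Prop}

\begin{proof}
Take $\Pi$ and $w$ from Lemma \ref{l:planar}, write $\Phi=(\Phi_1,\Phi_2)$, and put $b=\Hess\Phi(w,w)\in\R^2\setminus\{0\}$. We show that $e$ is an exit whenever $d\Phi(e)$ is not on the closed ray generated by $-b$. Again these vectors form a dense connected set.

For such an $e$, the $\psi$ in the span of $\Phi_1,\Phi_2$ with $d\psi(e)>0$ and $\Hess\psi(w,w)>0$ form a non-empty open set. The plane $\Pi$ is admissible for all of them outside finitely many lines. Fix one for which it is admissible, and take $\varphi\neq0$ in the span with $d\varphi(e)=0$.

Let $y_1,y_2$ be the basis of $\Pi$ dual to the linear factors of $d\varphi$ and $d\psi$. On functions of $y_1,y_2$ we have
\[
Q=d\varphi=\partial_1L,\qquad P=d\psi=\partial_2L,\qquad L=L(\partial_1,\partial_2),
\]
and admissibility says that $L(1,0)\neq0$. Choose $a\in\R^q$ with $L(1,0)a=1$, and write $\varsigma=|\sin y_1|$. We define three $2\pi$-periodic functions.

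Let $v_0(y_1)$ satisfy $v_0^{(r)}=a\sin y_1$. Then $Qv_0=\sin y_1$, $Pv_0=0$ and $D^rv_0=O(\varsigma)$.

Let $v_1={\rm Re}\,(h(y_1)e^{iy_2})$, with the $r$-jets of $h$ at $0$ and $\pi$ chosen so that $D^rv_1=w\cos y_2$ on the lines $\varsigma=0$. Since $w\in Z_L$, on these lines we have $Qv_1=Pv_1=0$, and also $\partial_1Pv_1=\partial_2Qv_1=0$. After multiplying $w$ and $v_1$ by a small constant,
\[
|Qv_1|\leq\varsigma/2,\qquad\qquad Pv_1=O(\varsigma^2).
\]

Put $c_0=\frac14\Hess\psi(w,w)>0$. Let $v_2={\rm Re}\,(\tilde h(y_1)e^{2iy_2})$ satisfy $Pv_2=-c_0\cos2y_2$ on the lines $\varsigma=0$. For this, let $\tilde h^{(r-1)}$ be a suitable complex multiple of $a$ at $0$ and $\pi$, with the lower derivatives zero.

Consider the pattern family $u_\lambda=\lambda(v_0+v_1)+\lambda^2v_2$. Taylor's formula gives
\begin{align*}
\varphi(z_0+U_\lambda)&=\lambda(\sin y_1+Qv_1)+O(\lambda^2),\\
\psi(z_0+U_\lambda)&=\lambda Pv_1+\lambda^2\big(2c_0\cos^2y_2-c_0\cos2y_2+O(\varsigma)\big)+O(\lambda^3).
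\end{align*}
Thus, for some $C_1$,
\[
|\varphi|\geq\lambda\varsigma/2-C_1\lambda^2,\qquad\qquad\psi\geq c_0\lambda^2-C_1(\lambda\varsigma^2+\lambda^3).
\]
If $\varsigma\leq4C_1\lambda$, then $\psi\geq c_0\lambda^2-O(\lambda^3)$. If $\varsigma\geq4C_1\lambda$, then $|\varphi|\geq\lambda\varsigma/4$. In both cases $\psi+4C_1|\varphi|\geq c_0\lambda^2/2$ for small $\lambda$.

Finally, replace $z_0$ by a nearby $z\in S$, keeping $\varphi$, $\psi$ and $\Pi$. The plane remains admissible, and $Z_\Pi$ is cut out by two independent equations. Hence $w$, $y_1$, $y_2$, $a$ and the prescribed jets can be chosen continuously in $z$, and the estimates are uniform. This proves (\ref{e:gain}).
\end{proof}

\subsection{Stratification}

We use the following standard facts about subanalytic sets, restricted to small coordinate boxes \cite{DM}. A set defined from them by a first order formula is subanalytic. The points near which such a set is a $C^3$ submanifold are dense in it. A subanalytic subset which is nowhere dense in it has smaller dimension.

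\begin{Thm}\label{t:strat}
Let $\Sigma$ be a non-empty tame singularity whose fibres have codimension at least two and contain no open piece of a critical flat. Then there is a tame singularity $\Sigma'\subset\Sigma$ of smaller dimension such that $\Sigma\setminus\Sigma'$ is a soft submanifold.
\end{Thm}

\begin{proof}
Let $S_0$ be the set of points near which $\Sigma$ is a $C^3$ submanifold on which $\pi$ has constant rank. It is open and dense in $\Sigma$. We allow its components to have different dimensions.

Let $S\subset S_0$ consist of the points which are not of gradient type, together with the curved points in the interior of the set of gradient type. Then $S$ is open in $\Sigma$, and it is soft by Propositions \ref{p:nongrad} and \ref{p:curved}. It is also dense, since by Lemma \ref{l:flat} a non-empty open subset of $S_0$ which missed $S$ would contain a piece of a critical flat.

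In any coordinates in which $\Sigma$ is subanalytic, $S$ is defined from $\Sigma$ by a first order formula. Hence $\Sigma'=\Sigma\setminus S$ is tame, closed in $\cR$, and of smaller dimension.
\end{proof}

\section{{\bf Existence Results for Umbilic Points}}

\subsection{Linear operators}

For linear operators no analyticity is needed, as there is only one stratum.

\begin{Thm}\label{t:linear}
Let $D:\Gamma(E)\to\Gamma(E')$ be a linear differential operator of order $r$ on $M$ with smooth coefficients, where $E'$ has rank at least two. Suppose that at each point the principal symbol has rows which are linearly independent over $\R$, and is not of gradient type. Then $f\mapsto Df$ is a weak homotopy equivalence from the sections with $Df$ nowhere zero to the nowhere zero sections of $E'$.

Moreover, if $Df$ agrees near a closed set $A$ with a nowhere zero section, then $f$ can be changed away from $A$ so that $Df$ is nowhere zero.
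\end{Thm}

\begin{proof}
Regard $D$ as a bundle map $J^r\to E'$. It is onto on $V$, so its kernel $S$ is a closed submanifold on which $\pi$ is a submersion. By Proposition \ref{p:nongrad}, $S$ is soft, and so by Theorem \ref{t:remove} it is removable in $J^r$. The map $(f,\gamma)\mapsto D(j^rf+\gamma_1)$, from formal passages to nowhere zero sections, has convex fibres and a continuous section. It is therefore a homotopy equivalence, and both statements follow.
\end{proof}

For example, the operator $\bar\partial^{\,r}$ on real functions, which appears in Loewner's index conjecture, is of gradient type only for $r=1$.

\subsection{Principal curvatures}

Let $\mathcal C$ be an open convex set of symmetric $n\times n$ matrices, invariant under orthogonal conjugation. Examples are given by strict convexity, positive mean curvature, and bounds $a<\kappa_i<b$ on the principal curvatures $\kappa_1\leq\dots\leq\kappa_n$.

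\begin{Thm}\label{t:hyp}
Let a closed $n$-manifold $M$ be immersed as a two-sided hypersurface in a Riemannian manifold, with shape operator in $\mathcal C$. Let $n=n_1+\dots+n_l$. The following are equivalent:
\begin{enumerate}
\item[(i)] $TM$ is a direct sum of subbundles of ranks $n_1,\dots,n_l$,
\item[(ii)] there are arbitrarily $C^1$-small regular homotopies, keeping the shape operator in $\mathcal C$, to immersions with $\kappa_j<\kappa_{j+1}$ everywhere for $j=n_1+\dots+n_i$, $1\leq i<l$.
\end{enumerate}
\end{Thm}

\begin{proof}
If (ii) holds, then the sums of principal spaces between consecutive gaps give (i).

Conversely, represent nearby immersions as normal graphs of small functions $f$, so that $r=2$ and $q=1$. The 1-jet of $f$ determines the induced metric, and the second fundamental form is a non-zero multiple of $D^2f$ plus terms of lower order. Orthonormal frames therefore identify each fibre of $\pi$ with the symmetric matrices, by means of the shape operator.

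Let $\cR$ correspond to $\mathcal C$, and $\Sigma$ to the matrices in $\mathcal C$ for which one of the required gaps closes. Then $\Sigma$ is tame. Its fibres lie in the set of matrices with a repeated eigenvalue, which has codimension two.

After a rotation, a critical flat consists of the symmetric matrices with a given first row. It contains a matrix with simple eigenvalues: take the remaining block diagonal, with large and widely separated entries. Hence the discriminant is a non-zero polynomial on the flat, and $\Sigma$ contains no open piece of it.

Let $W$ be the given shape operator. Averaging over the orthogonal group shows that $\frac1n(\tr W)I$ lies in $\mathcal C$. Make the splitting in (i) orthogonal, with projections $\pi_i$. For small $\eta>0$, the segment from $W$ to $\frac1n(\tr W)I+\eta\sum_ii\,\pi_i$ is a formal passage from $\cR$ to $\cR\setminus\Sigma$. The Main Theorem gives (ii).
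\end{proof}

Since orientable 3-manifolds are parallelizable, every closed orientable hypersurface in ${\mathbb E}^4$ is a $C^1$-limit of hypersurfaces with three distinct principal curvatures at every point.

By the theorem of Adams \cite{Ad}, the largest number of pointwise independent vector fields on $S^n$ is $8a+2^b-1$, where $n+1$ is an odd multiple of $2^{4a+b}$ and $0\leq b\leq3$. It equals $n$ only for $n=1,3,7$. For $n\geq2$ real line bundles on $S^n$ are trivial, so applying Theorem \ref{t:hyp} to the round sphere we obtain:

\begin{Cor}\label{c:adams}
There is a closed strictly convex hypersurface in ${\mathbb E}^{n+1}$ on which $\kappa_1,\dots,\kappa_j$ are everywhere simple iff $j\leq8a+2^b-1$.
\end{Cor}

\begin{proof}[Proof of Theorem \ref{t:cara}]
For a function $p$ on the unit sphere put $\mathcal B(p)=\nabla^2p+pI$. When $p$ is the support function of a strictly convex hypersurface, the eigenvalues of $\mathcal B(p)$ are its radii of curvature. For any $h$ and small $\eps$, the function $1+\eps h$ is such a support function, and $\mathcal B(1+\eps h)=I+\eps\mathcal B(h)$.

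By Corollary \ref{c:adams}, there is a convex hypersurface without repeated principal curvatures iff $n=1,3,7$. In these cases let $h$ be a polynomial which is $C^2$-close to its support function. Then $1+\eps h$ gives a real analytic example close to the sphere.

For general $n$, apply the Main Theorem on the flat torus $T^n$, with $\Sigma$ the set of Hessians with a repeated eigenvalue, to the passage $f=0$, $\gamma_t=t\operatorname{diag}(1,\dots,n)$. We obtain a periodic function $v$ on $\R^n$ whose Hessian has simple eigenvalues everywhere.

We close this up as in \cite{AU}. Put $u=gv$, where $g=\exp(-\delta(1+|x|^2)^{1/4})$. Then $D^2u=g\,(D^2v+O(\delta))$ uniformly, so for small $\delta$ the Hessian of $u$ has simple eigenvalues on all of $\R^n$.

In stereographic coordinates the round metric is $\omega^2|dx|^2$, with $\omega=2/(1+|x|^2)$. The function $h=\omega u$ and all its derivatives decay faster than any power, so $h$ extends smoothly to the pole, where it vanishes to infinite order. Modulo multiples of the metric,
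\[
\nabla^2h\equiv\omega D^2u-u\,\omega^2D^2(1/\omega)\equiv\omega D^2u .
\]
Hence the hypersurface with support function $1+\eps h$ has distinct principal curvatures everywhere except at the pole.
\end{proof}

\subsection{Affine umbilics}

A point of a strictly convex surface is an {\it affine umbilic} if the shape operator of the Blaschke normal is a multiple of the identity there. See \cite{CG} for the relation of such points to Loewner's conjecture.

\begin{Thm}\label{t:affine}
There are smooth closed strictly convex surfaces in ${\mathbb E}^3$, arbitrarily $C^\infty$-close to the round sphere, with exactly one affine umbilic.
\end{Thm}

\begin{proof}
Let the support function be $p=1+h$, and put $\phi=(\det\mathcal B(p))^{-1/4}$. At the point with unit normal $\nu$ the Blaschke normal is, up to sign, $\phi\nu+\nabla\phi$, and its differential is $\mathcal B(\phi)$. The affine umbilics are therefore the zeros of the trace-free tensor
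\[
\mathcal A(h)=\mathcal B(\phi)-\frac{\tr\mathcal B(\phi)}{\tr\mathcal B(p)}\,\mathcal B(p)=Dh+O(|j^4h|^2),
\qquad Dh=-{\textstyle\frac14}\nabla^2_0(\triangle+6)h ,
\]
where $\nabla^2_0$ is the trace-free Hessian. The symbol of $D$ is a multiple of $|\xi|^2(\xi_1^2-\xi_2^2,2\xi_1\xi_2)$, which is not of gradient type.

Let $D_0=-\frac14\nabla_0^2\triangle$ be the corresponding operator of the flat plane. By Theorem \ref{t:linear} on the torus, there is a periodic $v$ with $D_0v$ nowhere zero. Take $g$ and $\omega$ as above. At infinity, $\omega$ and all derivatives of $\log g$ and $\log\omega$ tend to zero. Hence in stereographic coordinates
\[
D(gv)=\omega^{-2}g\,(D_0v+o(1))\qquad\mbox{as }|x|\to\infty .
\]
Outside a large disc, $D(gv)$ thus agrees with a section that is nowhere zero on $\R^2$. The second part of Theorem \ref{t:linear}, on a larger closed disc, gives an $h$ which equals $gv$ near infinity and has $Dh\neq0$ on $\R^2$.

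This $h$ extends smoothly to the sphere and vanishes to infinite order at the pole. Near the pole $|Dh|\geq cg$, while $|j^4h|$ is at most $g$ times a power of $|x|$. Therefore $|j^4h|^2\leq C|Dh|$ on the whole sphere, and for small $\eps>0$ the only zero of $\mathcal A(\eps h)$ is the pole.
\end{proof}

\section{{\bf Concluding Remarks}}

\noindent{\bf Background}

Removal of singularities as a route to the $h$-principle goes back to Gromov and Eliashberg \cite{GE}. Its most general standard form is Gromov's theorem on thin singularities \cite{Gr}, \cite{EM}, which requires $\Sigma$ to have codimension two in each subspace $z+\xi^r\otimes\R^q$ that it does not contain. For a linear operator this asks for a symbol of rank at least two wherever it is non-zero, and so excludes scalar functions.

Mart\'inez-Aguinaga and del Pino \cite{MP} extended convex integration by avoiding bad directions, but they also show that, under mild assumptions, their method does not apply to real-valued functions. For one particular kind of second order scalar singularity, the caustics of Lagrangian submanifolds, there are removal theorems of Entov \cite{En} and \'Alvarez-Gavela \cite{AG2}, proved by surgery and by wrinkling.

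The Main Theorem differs from the theorem on thin singularities in two ways. Codimension is measured in the whole fibre, and the removal takes place inside an arbitrary open relation, which need satisfy no $h$-principle of its own.

\medskip
\noindent{\bf Transport and seeds}

Theorem \ref{t:islands} is a relative of the holonomic approximation theorem of Eliashberg and Mishachev \cite{EM}. Control of the cut-off in that theorem was obtained by \'Alvarez-Gavela \cite{AG1}, and a proof by corrugations was given by Massot and Theilli\`ere \cite{MT}. The profile in Lemma \ref{l:segment} is a standard corrugation. What we need in addition is that the full $r$-jet stays close to a prescribed path at every point.

The idea of using a doubly periodic function with nowhere vanishing trace-free Hessian, and of damping it to obtain a single umbilic, is that of Alp\"oge and Smith, as presented in \cite{AU}. Their seeds are explicit trigonometric polynomials for that one operator. Section \ref{s:seeds} shows that seeds exist for a general reason, and identifies the only obstruction to them.

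\medskip
\noindent{\bf What remains rigid}

When the fibres of $\Sigma$ contain critical flats and the coefficients vary, lower order terms come into play, and the Main Theorem says nothing. For $r=q=1$ every point of a fibre is a critical flat, and one is in the setting of Lagrangian and Legendrian intersection theory. Umbilic points are also singularities of a Lagrangian surface \cite{GK}, but of its tangent planes, and they fall on the flexible side.

Nor does the theorem bear on Hamburger's work \cite{Ha} on the conjecture for real analytic surfaces. Having no singular points is an open condition and survives analytic approximation. Having exactly one is not, and our examples with one singular point agree with a sphere to infinite order there. In dimensions three and seven no point is left over, so that the partially umbilic curves studied in \cite{LSG} can be absent even from an analytic convex hypersurface in ${\mathbb E}^4$.

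\appendix
\section{Notation}

\noindent
\begin{tabular}{ll}
$J^r$, $\pi$ & bundle of $r$-jets and its projection to $J^{r-1}$\\
$V$ & kernel of $\pi$, the space of $r$-th derivatives\\
$\cR$, $\Omega$ & open differential relations\\
$\Sigma$, $S$ & singularity and one of its strata\\
$X$, $A$ & $M$ times the parameter cube, and a closed subset\\
$(f,\gamma)$, $F_t$ & formal passage and its path $j^rf+\gamma_t$\\
$L$, $Z_L$ & scalar operator of order $r-1$ and its kernel in $V$\\
$u_\lambda$, $U_\lambda$ & pattern family and its $r$-th derivative\\
$\Phi_i$, $\sigma$ & functions vanishing on $S$ and their symbol\\
$\mathcal B(p)$ & radius of curvature operator $\nabla^2p+pI$
\end{tabular}

\end{document}
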